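\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\be}{\mathbf e}
\newcommand{\bd}{\mathbf d}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sing}{sing}

\title[Boundary singularities and the Gevrey threshold]{Boundary singularities of area-minimizing currents: arbitrary boundary multiplicity, points of infinite order, and the sharp Gevrey threshold}
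\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $n$-dimensional area-minimizing integral currents, of any codimension, whose boundary is a submanifold $\Gamma$ taken with an arbitrary integer multiplicity. For smooth $\Gamma$ the boundary singular set is known to be nowhere dense, yet it can have dimension $n-1$. We determine exactly, on the scale of Gevrey classes $G^s$, how much regularity restores Almgren's bound $n-2$.
\begin{itemize}
\item[1.] \emph{Dimension bound}: if $\Gamma$ and the ambient metric are of class $G^2$, the boundary singular set has Hausdorff dimension at most $n-2$.
\item[2.] \emph{Smooth boundaries}: for $C^\infty$ data, outside a set of dimension at most $n-2$, each boundary singularity is a point of infinite order contact with a smooth submanifold.
\item[3.] \emph{Sharpness}: the dimension bound fails in $G^s$ for every $s>2$ and every multiplicity.
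\end{itemize}
The threshold thus lies well beyond the quasi-analytic classes. Following the idea of the planar frequency function of Krummel and Wickramasekera, we measure the current against a fixed smooth comparison object and construct no center manifold at the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a smooth Riemannian metric on an open set $U\subset\R^{n+m}$, where $n\ge2$. Let $\Gamma\subset U$ be a smooth, oriented, properly embedded $(n-1)$-dimensional submanifold. We consider an $n$-dimensional locally area-minimizing integral current $T$ in $(U,g)$ with
\[
\partial T=q_0\cur{\Gamma},\qquad q_0\in\{1,2,3,\dots\}.
\]
Our results are local, so they apply in any Riemannian manifold.

We call $Z\in\Gamma$ \emph{two-sided} if the density satisfies $\Theta(T,Z)>q_0/2$. We call $Z$ \emph{regular} if, near $Z$, one of the following holds: $\spt T$ lies in a smooth embedded $n$-dimensional submanifold; or $T$ is a sum, with positive multiplicities, of smooth submanifolds with boundary $\Gamma$ which meet only along $\Gamma$. The remaining points of $\Gamma$ form the boundary singular set $\sing_bT$.

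\subsection{Historical context}
Almgren proved that the interior singular set has Hausdorff dimension at most $n-2$ (\cite{Alm}; see also \cite{DS14,DS16}). At the boundary, for $q_0=1$, points of density $1/2$ are regular by Allard's theorem \cite{All}, and Euclidean hypersurfaces have no singularities by the work of Hardt and Simon \cite{HS}. In higher codimension, De~Lellis, De~Philippis, Hirsch and Massaccesi \cite{DDHM} showed that $\sing_bT$ is nowhere dense. They also gave a $C^\infty$ example in which it has the same dimension as $\Gamma$, and conjectured the bound $n-2$ for those singularities which are not crossings. White's work \cite{Wh} suggests that additional regularity of $\Gamma$ should exclude such examples. De~Lellis and Zhao \cite{DZ} confirmed this for the linearized problem with $n=2$, $q_0=1$ and analytic data.

For $q_0\ge2$, points of minimal density were treated by De~Lellis, Nardulli and Steinbr\"uchel \cite{DNS} when $n=2$. In all dimensions, Fleschler and Resende \cite{FR} proved that the singular points of density $q_0/2$ form an $(n-3)$-rectifiable set. About two-sided singular points, the general result is that they are nowhere dense \cite{NR,FR}.

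This leaves two questions. Does Almgren's bound have a boundary analogue for higher multiplicity? How much regularity of the data does such a bound require? We know of no earlier general dimension bound for $q_0\ge2$, and of none for any $q_0$ under a hypothesis weaker than analyticity.

\subsection{Statements of the main theorems}
A smooth function $u$ is of \emph{Gevrey class} $G^s$ if locally $|D^ju|\le C^{j+1}(j!)^s$ for all $j$. A submanifold is of class $G^s$ if it is locally the graph of such a function. The class $G^1$ consists of the analytic functions, while $G^s$ contains cut-off functions for every $s>1$.

\begin{main}\label{A}
If $g$ and $\Gamma$ are of class $G^2$, then $\dim_{\mathcal H}\sing_bT\le n-2$, for all $n$, $m$ and $q_0$.
\end{main}

\begin{main}\label{B}
Let $s>2$, $n,m\ge2$, $q_0\ge1$ and $0<d<\frac{s-2}{s-1}$. There is an area-minimizing current $T$ in Euclidean $\R^{n+m}$ with $\partial T=q_0\cur\Gamma$ and $\Gamma$ of class $G^s$, such that $\dim_{\mathcal H}\sing_bT\ge n-2+d$.
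\end{main}

At points of density $q_0/2$, Theorem~\ref{A} rests on the result of \cite{FR} quoted above. Our contribution concerns two-sided points, and it has two parts.

\begin{definition}
A two-sided point $Z$ has \emph{infinite order} if there is a smooth $n$-dimensional submanifold $M$, containing $\Gamma$ near $Z$, such that both the mean curvature of $M$ and the function $\dist(\cdot,M)$ on $\spt T$ vanish to infinite order at $Z$. Otherwise $Z$ has \emph{finite order}.
\end{definition}

\begin{main}\label{C}
If $g$ and $\Gamma$ are smooth, the set of two-sided points of finite order has Hausdorff dimension at most $n-2$.
\end{main}

\begin{main}\label{D}
If $g$ and $\Gamma$ are of class $G^2$, every two-sided point of infinite order is regular.
\end{main}

\subsection{The present approach}
The planar frequency function of Krummel and Wickramasekera \cite{KW1,KW3} compares a current directly with a fixed tangent plane. Its approximate monotonicity comes from the first variation formula, with error terms that are summable once the current decays. In \cite[Section~3]{KW3} it bounds the dimension of the set of interior branch points of planar frequency $\ne2$, with no use of a center manifold.

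That feature is valuable at a two-sided boundary point. There the averages of the sheets on the two sides of $\Gamma$ need not match, so there is no evident center manifold. We replace the tangent plane by a fixed graph which contains $\Gamma$ and is minimal to high order. A blow-up then fails to detect singularities only if it is a single odd harmonic function, and such a function can be absorbed into the comparison graph. No finite frequency is exceptional any longer, and this gives Theorem~\ref{C}.

To see what happens at infinite order, add to $\cur{\mathbb C\times\{0\}}$ the graph of $\exp(-(i/\zeta)^\beta)$ over the upper half-plane, where $0<\beta<1$. This current is minimizing, its boundary is of class $G^{1+1/\beta}$, and the origin is a singular point of infinite order. There is no such example with $\beta=1$: by Watson's theorem \cite{Wat}, a holomorphic function bounded by $e^{-c/|\zeta|}$ on a half-disk vanishes.

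Our proof of Theorem~\ref{D} follows this pattern. A $G^2$ boundary need not lie in the interior of any minimal submanifold, so we compare $T$ with its own Taylor polynomials. The comparison of degree $N$ can be controlled up to radius $c/N$, and this shows that the sheets of $T$ are $e^{-c/|x|}$-close to each other. We then prove a theorem of Watson type for minimizing currents and apply it on each side of $\Gamma$.

\subsection{Relation to earlier methods}
Lemma~\ref{convex} is a boundary version of the Weiss-type form of planar frequency monotonicity in \cite[Section~6]{KW3}. We track the dependence on the homogeneity, using polynomial weights as in \cite{Zhu}. Brena and Decio \cite{BD} used a frequency relative to a smooth minimal submanifold in the interior. Monotonicity formulas relative to polynomial expansions are familiar from the obstacle problem \cite{FS,FZ}.

Section~\ref{sec:est} adapts the comparison and Gehring-type arguments of \cite{DS14}. The subtraction of an odd harmonic function is taken from \cite{DZ}, and the counting of good scales is in the spirit of \cite{CN}. Halavati and Spolaor \cite{HSp} derived Carleman estimates for multi-valued maps from inner and outer variations. The patching in Section~\ref{sec:watson}, carried out away from $\Gamma$, is a simple relative of Almgren's center manifold construction. The examples combine the crossing singularities of \cite{DDHM} with a classical construction of boundary zero sets (cf.\ \cite{Hr}).

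\subsection{Organization of the paper}
Sections~\ref{sec:prelim} and~\ref{sec:est} linearize $T$ about a nearly minimal graph. Section~\ref{sec:convex} contains the convexity estimate, and Section~\ref{sec:dim} the proof of Theorem~\ref{C}. Sections~\ref{sec:gevrey} and~\ref{sec:watson} treat points of infinite order. The remaining theorems are proved in Section~\ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and known results}
We write $X=(x,y)\in\R^n\times\R^m$, $x=(x',t)\in\R^{n-1}\times\R$ and $\pi(X)=x$. Balls in $\R^n$ and $\R^{n+m}$ are $B_r(x)$ and $\bB_r(X)$, and $\bC_r(x)=B_r(x)\times\R^m$. Centers at the origin are omitted.

We use the standard monotonicity and compactness theory at the boundary (\cite{All}, \cite[Chapter~3]{DDHM}, \cite{FR}). Locally $\|T\|(\bB_r(X))\le\Lambda r^n$ for some $\Lambda$. Rescalings about points of $\Gamma$ subconverge to minimizers, together with their mass measures and supports. The limit is a cone about any boundary point at which its mass ratios are constant. By stratification \cite{Wh2}, outside a set of dimension at most $n-2$, each $Z\in\Gamma$ has a tangent cone invariant along $T_Z\Gamma$.

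Such a cone is a sum of half-planes. Two of these with opposite boundaries form a minimizing cycle, hence a plane. So either the density is $q_0/2$, or after a rotation the cone is $q\cur{\R^n\times\{0\}}$, where
\[
q(x)=q_+\ \text{ for } t>0,\qquad q(x)=q_-\ \text{ for }t<0,\qquad q_+-q_-=q_0,\quad q_-\ge1 .
\]
We call the latter cones \emph{flat}. Unless stated otherwise, constants depend only on $n,m,q_+,\Lambda$.

Let $\mathcal A_Q=\mathcal A_Q(\R^m)$. Lipschitz maps from subsets of a Euclidean space to $\mathcal A_Q$ have Lipschitz extensions, and there is a bi-Lipschitz embedding $\bxi:\mathcal A_Q\to\R^D$ with $|D(\bxi\circ f)|=|Df|$ \cite[Theorem~1.7, Corollary~2.2]{DS11}. We also need the following result, which does not assume minimality.

\begin{theorem}[{\cite[Proposition~3.2 of the arXiv version]{DS14}}]\label{lip}
Let $S$ be an integral current with bounded support, with no boundary in $\bC_4$, and with $\pi_\#S=Q\cur{B_4}$. Put $\be_S(A)=\|S\|(A\times\R^m)-Q|A|$, and let $\mathbf m\be_S$ be the non-centered maximal function over balls in $B_4$. If $C\be_S(B_4)<\lambda<1$, there is $u:B_3\to\mathcal A_Q$ with $\Lip u\le C\sqrt\lambda$ whose graph equals $S$ over $B_3\cap\{\mathbf m\be_S<\lambda\}$.
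\end{theorem}

\subsection{Variational identities relative to a graph}
Fix a small constant $\delta_0>0$.

\smallskip
\noindent\textbf{Hypothesis $(\star)$.} The set $\Omega\subset\R^n$ is open, $g$ is a metric on $\Omega\times\{|y|<1\}$, and $\Gamma=\{t=0,\,y=0\}$. The current $T$ is area-minimizing there and is supported in $\{|y|\le1/2\}$, with
\[
\partial T=q_0\cur\Gamma,\qquad\pi_\#T=q\cur\Omega,\qquad\|T\|(\bB_r(X))\le\Lambda r^n\ \text{ for all balls}.
\]
The function $\varphi\in C^\infty(\Omega,\R^m)$ vanishes on $\{t=0\}$, and $\delta:=\|g-g_{\rm eucl}\|_{C^{10}}+\|\varphi\|_{C^6}\le\delta_0$. We allow $\Omega$ to miss $\{t=0\}$.
\smallskip

Let $H=H(\varphi)=\Delta\varphi+\cdots$ be the Euler--Lagrange expression of the $g$-area of graphs. Let $M$ be the graph of $\varphi$, with induced metric $h$, and put $a^{ij}=\sqrt{\det h}\,h^{ij}$. Let $S(x)$ be the positive definite matrix for which $|S(x)w|$ is the $g$-length of the component of $(0,w)$ normal to $M$. We use the coordinates $(x,v)$, where
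\[
v=S(x)(y-\varphi(x)),
\]
and we put $\tilde H=S^{-1}H$. Unless stated otherwise, $\|T\|$ and the unit orientation $\xi$ refer to the Euclidean metric of these coordinates. This changes masses by a factor $1+O(\delta)$. Put $\xi^0=dx(\xi)$ and $\vartheta=|\xi-e_1\wedge\dots\wedge e_n|$, and define the excess measure
\[
\be(A)=\be_T(A)=\frac12\int_{A\times\R^m}\vartheta^2\,d\|T\|=\|T\|(A\times\R^m)-\int_Aq .
\]
Its density with respect to Lebesgue measure is denoted by $\bd$, with $\bd=\infty$ on the singular part.

Let $\mathbf p$ be a retraction onto $M$ of the form $(x,v)\mapsto(x+K(x)v,0)$ whose differential along $M$ is the $g$-orthogonal projection. The closed form $\omega=\mathbf p^*{\rm vol}_M$ is defined where $|v|\le\dist(x,\partial\Omega)$, which will always suffice. Thus $T$ minimizes the integral of $\Phi(\xi)=|\xi|_g-\omega(\xi)$. On the graph of a matrix $P$ with $|P|\le1$, normalized by $\xi^0=1$,
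\begin{equation}\label{normal}
\Phi=\tfrac12a(P,P)-\tilde H\cdot v+\mathcal R(x,v,P),\qquad a(P,P)=a^{ij}P_i\cdot P_j .
\end{equation}
Here $\mathcal R$ is bounded in $C^4$, and $\mathcal R,\partial_v\mathcal R,\partial_P\mathcal R,\partial_P^2\mathcal R$ vanish at $(x,0,0)$. Indeed, at $v=0$ this is the expansion of the area of a plane minus the area of its projection to $TM$. The term linear in $v$ is then determined by the Euler--Lagrange expression. In the Euclidean case with $\varphi=0$ we have $\Phi=\vartheta^2/2$ on unit $n$-vectors, so in general
\begin{equation}\label{Phi}
|\Phi-\tfrac12\vartheta^2|\le C\delta(\vartheta^2+|v|^2)+C|H||v| .
\end{equation}

Where the tangent plane of $T$ is the positively oriented graph of some $P$ with $|P|\le1$, we regard $P$ as a function on $T$. We write $\int^*$ for integration over this set against $\xi^0\|T\|$. Elsewhere $\vartheta\ge c>0$. Put $\mathfrak l=|v|(|v|+|P|)$.

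\begin{lemma}\label{identities}
Assume $(\star)$. Let $\phi$ be a function and $V$ a vector field, both compactly supported in $\Omega$. Then
\begin{align}
&\int^*\phi\,a(P,P)+v\cdot P(aD\phi)-\phi\,\tilde H\cdot v\label{outer}\\
&\qquad=O\Big(\int^*|\phi|\mathfrak l+|D\phi||v|^2\Big)+O\Big(\int(|\phi|\vartheta^3+|D\phi||v|\vartheta^2)\,d\|T\|\Big),\nonumber\\
&\int|v|^2\dv V\,\xi^0\,d\|T\|+2\int^*v\cdot PV=O\Big(\int|V||v|\vartheta^3\,d\|T\|\Big).\label{stokes}
\end{align}
If $V$ is tangent to $\{t=0\}$, then also
\begin{align}
&\int^*\tfrac12\dv(a^{ij}V)P_i\cdot P_j-a^{ij}D_iV^kP_j\cdot P_k+\tilde H\cdot PV\label{inner}\\
&\qquad=O\Big(\int^*(|V|+|DV|)\mathfrak l\Big)+O\Big(\int(|V|+|DV|)\vartheta^3\,d\|T\|\Big).\nonumber
\end{align}
\end{lemma}

\begin{proof}
The flows of $\phi\,v\cdot\partial_v$ and $V\cdot\partial_x$ preserve $\Gamma$. Differentiate the integral of $\Phi$ along them, using \eqref{normal} and the bounds
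\[
|\mathcal R|+|\partial_x\mathcal R|\le C(\mathfrak l+|P|^3),\qquad|\partial_v\mathcal R|\le C(|v|+|P|),\qquad|\partial_P\mathcal R|\le C(|v|+|P|^2).
\]
This gives \eqref{outer} and \eqref{inner}. In the latter, the term with $\tilde H$ has been integrated by parts using $\partial T(\tilde H\cdot v\,\iota_Vdx)=0$. Identity \eqref{stokes} expresses $\partial T(|v|^2\iota_Vdx)=0$.
\end{proof}

We refer to the error terms containing $\vartheta$ as \emph{cubic}.

\subsection{Admissible multi-valued functions}
Let $\mathcal Y=q_0\cur0+\mathcal A_{q_-}\subset\mathcal A_{q_+}$. This is a bi-Lipschitz copy of $\mathcal A_{q_-}$. A $W^{1,2}$ map $f$ with values in $\mathcal A_{q_+}$ is \emph{admissible} if $f\in\mathcal Y$ a.e.\ on $\{t<0\}$. Its \emph{free values} $f_1,\dots,f_{q(x)}$ are obtained by deleting $q_0$ zeros when $t<0$. A \emph{minimizer} is an admissible map which locally minimizes Dirichlet energy among admissible maps.

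Put $\Xi=(\bxi,\dist(\cdot,\mathcal Y))$. There is a Lipschitz map $\brho:\R^{D+1}\to\mathcal A_{q_+}$ with
\[
\brho\circ\Xi={\rm id},\qquad\brho(\R^D\times\{0\})\subset\mathcal Y .
\]
To construct it, first extend $\Xi^{-1}$ from $\Xi(\mathcal Y)$ to a $\mathcal Y$-valued Lipschitz map on $\R^D\times\{0\}$. Its union with $\Xi^{-1}$ is Lipschitz, because $\dist(A,\mathcal Y)\le|\Xi(A)-w|$ for all $w\in\R^D\times\{0\}$. Now extend once more. We call an $\R^{D+1}$-valued map admissible if its last component vanishes on $\{t\le0\}$.

\section{A priori estimates and blow-ups relative to a nearly minimal graph}\label{sec:est}

\subsection{Construction of competitors}
Assume $(\star)$, and let $T'-T$ be a cycle compactly supported over a ball $B$. Let $b$ be the supremum of $|v|$ on $\spt T$ over $B$. Projecting $v$ onto $\{|v|\le b\}$ does not increase $\be_{T'}$. Hence minimality and \eqref{Phi} give
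\begin{equation}\label{qm}
\be_T(B)\le(1+C\delta)\,\be_{T'}(B)+C\big(\delta b^2+b\sup\nolimits_B|H|\big)|B| .
\end{equation}

\begin{lemma}\label{competitor}
Let $T_k$ be integral currents in $\bC_4$ with bounded support, $\partial T_k=q_0\cur\Gamma$, $\pi_\#T_k=q\cur{B_4}$ and $\be_k(B_4)\le E_k\to0$. There are admissible Lipschitz maps $U_k:B_3\to\R^{D+1}$ and sets $K_k\subset B_3$ with the following properties.
\begin{enumerate}
\item[(i)] We have $|B_3\setminus K_k|\to0$ and $\int|DU_k|^2\le C$. Over $K_k$, the current $T_k$ is the graph of the free values of $\sqrt{E_k}\,\brho(U_k)$. Almost everywhere on $K_k$ we have $U_k=\Xi(\brho(U_k))$ and $E_k|D\brho(U_k)|^2\le(2+o(1))\bd_k$.
\item[(ii)] Let $0<r<r'<3$, $A=B_{r'}\setminus B_r$ and $\nu_k=|DU_k|^2dx+\be_k/E_k$. Let $V_k$ be admissible maps with $\Lip V_k$ and $\|U_k-V_k\|_{L^2}$ bounded. Then there are currents $T_k'$, with $T_k'-T_k$ a cycle compactly supported in $\bC_{r'}$, such that
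\[
\frac{\be_{T_k'}(B_{r'})}{E_k}\le\frac12\int_{B_r}|D\brho(V_k)|^2+C\int_A\Big(|DV_k|^2+\frac{|U_k-V_k|^2}{(r'-r)^2}\Big)+C\nu_k(A)+o(1).
\]
\end{enumerate}
The same holds, with no admissibility conditions, on a ball which misses $\{t=0\}$.
\end{lemma}

\begin{proof}
We omit $k$. Put $\lambda=E^{1/(2n)}$, $K=B_3\cap\{\mathbf m\be<\lambda\}$ and $K'=B_3\cap\{\mathbf m\be<C_0\lambda\}$, with $C_0$ large. The current $T^\circ=T+q_0\cur{\{t<0,v=0\}}$ has no boundary, and its excess measure is at most $\be$. Theorem~\ref{lip} gives $u$, with $\Lip u\le C\sqrt\lambda$, whose graph is $T^\circ$ over $K'$. At almost every point of $K'\cap\{t<0\}$ we have $\bd<1$. There the slice of $T$ is a positive measure, and so $u\in\mathcal Y$.

The weak $L^1$ estimate gives $|B_3\setminus K|\le CE/\lambda$. For $x\in K$ it also gives $|B_s(x)\cap B_3\setminus K'|\le Cs^n/C_0$ for all $s$. Hence $\dist(u,\mathcal Y)\le C\sqrt\lambda\,t_+$ on $K$. Define $U$ by truncating the last component of $\Xi(u/\sqrt E)$ at $C\sqrt{\lambda/E}\,t_+$. This changes nothing on $K$, and (i) follows from the area formula.

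For (ii), take a cut-off $\chi$ equal to $0$ on $B_r$ and to $1$ outside $B_{(r+r')/2}$. Let $G$ be the graph of the free values of $\sqrt E\,\brho(\chi U+(1-\chi)V)$. The Lipschitz constant of this map tends to zero. For some $s\in((r+r')/2,r')$, the slice of $T-G$ on $\partial\bC_s$ is a cycle of mass $O(E/\lambda)$. It bounds a current $R$ in $\overline{\bC}_s$ of mass $O((E/\lambda)^{n/(n-1)})=o(E)$. Replace $T$ in $\bC_s$ by $G+R$, and expand the area of $G$.
\end{proof}

\subsection{Height, excess and cubic error estimates}

\begin{lemma}\label{estimates}
There are $\eps_0,\alpha\in(0,1)$ with the following property. Assume $(\star)$, let $B_r(x_0)\subset\Omega$ with $r\le1$, and suppose
\[
r^{-n-2}\int_{\bC_r(x_0)}|v|^2\,d\|T\|+r^2\sup_{B_r(x_0)}|H|^2\le\eps^2\le\eps_0^2 .
\]
Then $|v|\le C\eps r$ on $\spt T\cap\bC_{r/2}(x_0)$, and
\[
\be(B_{r/2}(x_0))\le C\eps^2r^n,\qquad\int_{\bC_{r/2}(x_0)}\vartheta^3\,d\|T\|\le C\eps^{2+\alpha}r^n .
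\]
\end{lemma}

\begin{proof}
Rescale to $r=1$. In this proof, balls with no indicated center are centered at $x_0$. The interior lower density bound gives $|v|\le C\eps^{2/(n+2)}$ over $B_{7/8}$.

\emph{Step 1: Height.} Let $d$ be the $g$-distance to $M$. Its Hessian expansion shows that, on an $n$-plane making an angle $\theta$ with $M$,
\[
{\rm tr}\,\nabla^2(d^2)\ge c\theta^2-Cd(\theta+d+\eps)\ge-C(d^2+\eps^2).
\]
Thus $w=(d^2-\eps^2)_+$ vanishes near $\Gamma$ and satisfies $\Delta_Tw\ge-C(w+\eps^2)$ weakly. Moser iteration with the Michael--Simon inequality \cite{MS} gives $|v|\le C\eps$ over $B_{3/4}$.

\emph{Step 2: Excess.} Let $s<s'\le7/8$, and let $\chi$ be a cut-off equal to $0$ on $B_s$ and to $1$ outside $B_{s'}$. Compare $T$ with its image under $(x,v)\mapsto(x,\chi v)$. By \eqref{Phi},
\[
\be(B_s)\le C\be(B_{s'}\setminus B_s)+C(s'-s)^{-2}\eps^2 .
\]
Filling the hole and iterating gives $\be(B_{3/4})\le C\eps^2$.

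\emph{Step 3: A reverse H\"older inequality.} We claim that for each $\theta>0$ there is $\sigma>0$ with the following property. If a current as in Lemma~\ref{competitor} has total excess at most $E\le\sigma$, and $\int\bd^{1/2}dx\le\sigma\sqrt E$, then it has a competitor of excess at most $\theta E$ over a concentric ball of radius between $1$ and $3$.

Otherwise take counterexamples with $\sigma\to0$. By (i), $DU_k\to0$ in $L^1$. Let $V_k$ be the mean of $U_k$ over the lower half of the ball. Then $U_k-V_k\to0$ in $L^2$. Among sufficiently many disjoint annuli, one satisfies $C\nu_k(A)\le\theta/2$ for infinitely many $k$. Now (ii) gives a contradiction.

\emph{Step 4: Iteration over levels.} Let $\eps\le\lambda\le\sqrt\eps$, and let $x\in B_{5/8}$ satisfy $\bd(x)>\lambda$. Choose $s$ such that the average of $\be$ is at least $\lambda$ on $B_s(x)$, and at most $\lambda$ on $B_{s'}(x)$ for $2s\le s'\le1/8$. Then $s\le C\eps^{1/n}$.

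Apply Step 3 and \eqref{qm} on $B_{4s}(x)$ if this ball misses $\{t=0\}$. Otherwise apply them on the ball of radius $20s$ about the nearest point of $\{t=0\}$. With $\theta$ small, we find that the mean of $\bd^{1/2}$ over $B_{24s}(x)$ is at least $c\sqrt\lambda$. The sets $\{\bd\le\lambda/L\}$ and $\{\bd>L\lambda\}$ each contribute at most $\sqrt{\lambda/L}$ to this mean. So, for a large constant $L$,
\[
\be(B_{120s}(x))\le C\be\big(B_{24s}(x)\cap\{\lambda/L<\bd\le L\lambda\}\big).
\]
Put $F(\rho,\lambda)=\be(B_\rho\cap\{\bd>\lambda\})$. Vitali's lemma and hole filling give
\[
F(\rho,L\lambda)\le\tfrac C{C+1}\,F(\rho+C\eps^{1/n},\lambda/L)\qquad(\rho\le5/8).
\]
Iterating $c|\log\eps|$ times, we get $F(1/2,\sqrt\eps)\le C\eps^{2+\alpha}$, with $\alpha\le1/4$. Over the set $\{\bd\le\sqrt\eps\}$, the area formula gives $\vartheta^2\le2\sqrt\eps$ at $\|T\|$-almost every point. The last estimate follows.
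\end{proof}

\subsection{Blow-ups and their zero sets}

\begin{lemma}\label{blowup}
Let $(T_k,g_k,\varphi_k)$ satisfy $(\star)$ on $B_1$ with $\delta_k\to0$. Suppose $\int|v|^2d\|T_k\|\le2\eps_k^2$ and $\sup|H_k|=o(\eps_k)$, where $\eps_k\to0$. After passing to a subsequence, there is a minimizer $f$ on $B_{1/4}$ such that
\[
\eps_k^{-2}\int_{B\times\R^m}|y-\varphi_k-\eps_k\zeta|^2\,d\|T_k\|\to\int_B\sum_{i\le q(x)}|f_i-\zeta|^2
\]
for every ball $B\subset B_{1/4}$ and every bounded continuous $\zeta(x)$. Moreover, any sequence of minimizers bounded in $W^{1,2}$ subconverges locally, in $L^2$ and in energy, to a minimizer.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{estimates}, and then Lemma~\ref{competitor} on $B_{1/2}$. Up to a fixed normalizing factor we may take $E_k=\eps_k^2$. A subsequence of $U_k$ converges in $L^2$ to $\Xi(f)$, with $f$ admissible. Since $|v|\le C\eps_k$, the integrals converge as stated. By (i) and lower semicontinuity, $\frac12\int_{B_r}|Df|^2\le\liminf\be_k(B_r)/E_k$.

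Let $f'$ be admissible and equal to $f$ outside $B_r$. We may assume that $\partial B_r$ is null for the weak limit of $\nu_k$. There are admissible maps $V$ with $\Lip V\le CL$ which agree with $\Xi(f')$ outside a set of measure $o(L^{-2})$ as $L\to\infty$. To obtain them, use the usual Lipschitz truncation, cut off the last component at $\pm Lt_+$, and apply Hardy's inequality.

Use (ii) with $V_k=V$, together with \eqref{qm}. Let $k\to\infty$, then $L\to\infty$, then $r'\downarrow r$. We get $\int_{B_r}|Df|^2\le\int_{B_r}|Df'|^2$. The last assertion follows from the same interpolation with $U_k=\Xi(f_k)$; the choice $f'=f$ gives convergence of the energy.
\end{proof}

We call a minimizer \emph{trivial} if all its free values equal a single harmonic function which is odd in $t$.

\begin{lemma}\label{linear}
Let $f$ be a non-trivial minimizer on $B_{1/4}$. The set of $z\in\{t=0\}$ with $\int_{B_\rho(z)}|f|^2=O(\rho^{n+1})$ has Hausdorff dimension at most $n-2$.
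\end{lemma}

\begin{proof}
The sum $\sigma=\sum f_i$ is in $W^{1,2}$ and is harmonic off $\{t=0\}$. Hence
\[
\zeta(x',t)=\frac{\sigma(x',t)-\sigma(x',-t)}{q_++q_-}
\]
is odd and harmonic. Subtract $\zeta$ from the free values. This preserves admissibility and the set in question. It preserves minimality too, since $\int D\sigma\cdot D\zeta$ depends only on boundary values. So we may assume that $\sigma$ is even and $f\ne0$.

Outer variations, and inner variations tangent to $\{t=0\}$, are permitted. So Almgren's frequency is monotone at each point of $\{t=0\}$, as in \cite[Theorem~3.15]{DS11}. In particular $f$ does not vanish identically near any such point. At the points in question the frequency is at least $1/2$.

Suppose these points form a set of dimension greater than $n-2$. Compactness of minimizers and dimension reduction then give a non-zero homogeneous minimizer of positive degree which depends only on $t$ and has $\sigma$ even. Its free values are $a_it$ for $t>0$ and $b_jt$ for $t<0$. Any $a_it$ and $b_jt$ join to form a function which can be varied freely, so $a_i=b_j$. Since $q_-\ge1$, all the slopes are equal. Since $\sigma$ is even, they vanish, which is a contradiction.
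\end{proof}

\section{A convexity estimate for the height, with explicit dependence on the homogeneity}\label{sec:convex}

For functions on $\spt T$ and on $\R^n$ respectively, we write
\[
\|u\|_r^2=r^{-n}\int_{\bC_r}|u|^2\,d\|T\|,\qquad|u|_r^2=r^{-n}\int_{B_r}q|u|^2\,dx .
\]

\begin{lemma}\label{convex}
There are constants $\eta_0,C_1,C$, independent of $\mu$, such that the following holds. Let either $\mu=\frac12$ and $0<r_0<R$, or $\mu\ge2$ and $r_0=0$. Put $R'=(1+\frac1{2\mu})R$, and assume $(\star)$ on $B_{R'}$ with $a(0)=I$. Let $A>0$, $\mu R\le\eta\le\eta_0$ and $\eps_1=(\eta/2\mu)^{C_1}$. Suppose that for all positive $r\in[r_0,R']$:
\begin{enumerate}
\item[(a)] $\|v\|_r\le Ar^\mu$;
\item[(b)] $|H|_r\le\eta\mu AR^{-1}r^{\mu-1}$ and $\sup_{B_r}|H|\le(2\mu)^{2n}Ar^{\mu-2}$;
\item[(c)] $r^{-1}\|v\|_r+r\sup_{B_r}|H|\le\eps_1\big(\sqrt{r/R}+\sqrt{r_0/r}\big)$.
\end{enumerate}
Then, for positive $r\in[r_0,R]$, the function $r^{-2\mu}\|v\|_r^2$ differs by at most $C\eta A^2$ from a convex function of $\log r$.
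\end{lemma}

\begin{proof}
Put $\varpi=(r/R)^{\alpha/2}+(r_0/r)^{\alpha/2}$. We call a quantity \emph{negligible} if it is $O(\eta\varpi A^2r^{n+2\mu})$, and we write $\approx$ for equality up to such quantities. Note that $\mu rA^2r^{n+2\mu}$ is negligible.

\emph{Step 1: Error terms.} Apply Lemma~\ref{estimates} on balls of radius $r/(4\mu)$. With $r''=(1+\frac1{4\mu})r$, we obtain
\[
r^2\int_{\bC_{r''}}(\vartheta^3+r^{-1}|v|\vartheta^2)\,d\|T\|\le C(2\mu)^C\eps_1^\alpha\,\varpi A^2r^{n+2\mu}.
\]
If $C_1$ is large, all cubic terms below are therefore negligible, even after multiplication by $\mu^2$. The same is true of the errors made in exchanging $\int^*$, $\xi^0\|T\|$ and $\|T\|$ when integrating $|v|^2$, and in replacing $\int^*$ by $q\,dx$ when integrating $r^4|H|^2$.

In \eqref{outer}, take $\phi$ to be the square of a cut-off between $B_r$ and $B_{r''}$. This gives
\begin{equation}\label{cacc}
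r^2\int^*_{\bC_r}|P|^2\le C\mu^2A^2r^{n+2\mu},\qquad r\int^*_{\bC_r}\mathfrak l\le C\mu A^2r^{n+2\mu}.
\end{equation}
From now on $\phi=(r^2-|x|^2)_+$. Integrating (a), (b) and \eqref{cacc} over the radii below $r$ shows that each factor $\phi$ in an integrand may be replaced by $Cr^2/\mu$. For $\mu=\frac12$ this is trivial. Hence each of
\[
r\int^*\phi|P|^2,\qquad\mu\int^*\phi\,\mathfrak l,\qquad\int^*\phi|H||v|,\qquad\int^*\phi^2|H|^2
\]
is negligible. Put $u_1=Px$ and $u_2=P(ax)$. Since $|u_1-u_2|\le Cr^2|P|$, the integrals of $|v||u_1-u_2|$ and $|u_1-u_2|^2$ over $\bC_r$ are negligible too.

\emph{Step 2: Differential inequalities.} Put
\[
\mathsf H(r)=\int_{\bC_r}|v|^2\xi^0\,d\|T\|,\qquad\mathsf D(r)=\int^*\phi\,a(P,P).
\]
Use \eqref{stokes} with radial fields, \eqref{outer} with $\phi$, and \eqref{inner} with $V=\phi x$. We find that $\mathsf H$ is locally Lipschitz and that, for almost every $r$,
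\begin{align*}
\mu r\mathsf H'&\approx\mu n\mathsf H+2\mu\int^*_{\bC_r}v\cdot u_1,\\
\mu\mathsf D&\approx2\mu\int^*_{\bC_r}v\cdot u_2+\mu\int^*\phi\,\tilde H\cdot v,\\
r\mathsf D'&\approx n\mathsf D+4\int^*_{\bC_r}u_1\cdot u_2+2\int^*\phi\,\tilde H\cdot u_1 .
\end{align*}
Let $\mathsf y=r^{-n-2\mu}\mathsf H$ and $\mathcal W=r^{-n-2\mu}(\mathsf D-2\mu\mathsf H)$, and let a dot denote $d/d\log r$. The first two relations give $|\dot{\mathsf y}-\mathcal W|\le C\eta\varpi A^2$. All three give
\[
r^{n+2\mu}\dot{\mathcal W}\approx\int^*_{\bC_r}(u_1-\mu v)\cdot\big(4(u_1-\mu v)+4(u_2-u_1)+2\phi\tilde H\big).
\]
Completing the square yields $\dot{\mathcal W}\ge-C\eta\varpi A^2$. Finally, $\ddot\varpi=\alpha^2\varpi/4$ and $\int\varpi\,d\log r\le C$. So a primitive of $\mathcal W$, plus a large multiple of $\eta A^2\varpi$, is the required convex function.
\end{proof}

\begin{corollary}\label{persist}
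In Lemma~\ref{blowup}, let $Z_k=(z_k,0)\in\Gamma$ with $z_k\to z\in B_{1/8}$. Suppose that every limit of rescalings of $T_k$ about $Z_k$, at scales tending to zero, is a cone. Then $\int_{B_\rho(z)}|f|^2=O(\rho^{n+1})$.
\end{corollary}

\begin{proof}
After a translation and a linear change of $x$ tending to the identity, we may assume $z_k=0$ and $a(0)=I$. Fix a small $\eta$, and take $\mu=\frac12$ and $R=\eta$. Put
\[
\mathsf y(r)=r^{-1}\|v\|_r^2,\qquad\mathsf M(r)=\max\Big\{\eps_k^2,\ \sup_{[r,2R]}\mathsf y\Big\}.
\]
The function $\mathsf M$ is continuous, because $r^{n+1}\mathsf y$ is non-decreasing. Define $r_0$ by $\mathsf M(r_0)=\eps_1^2r_0$. Then $r_0\to0$ as $k\to\infty$, and Lemma~\ref{convex} applies with $A^2=\mathsf M(r_0)$.

Since $\mathsf y\le C\eps_k^2$ on $[R,2R]$, convexity shows that either $A^2\le C\eps_k^2$ or $\mathsf y(r_0)\ge\frac34A^2$. Suppose the latter holds for infinitely many $k$. The rescalings by $r_0$ then subconverge to a cone with non-zero height, and the height bound of Lemma~\ref{estimates} lets us pass to the limit in cylinders. Hence $\mathsf y(2r_0)/\mathsf y(r_0)\to2$, contradicting $\mathsf y(2r_0)\le A^2$. So $\mathsf y\le C\eps_k^2$ on $[r_0,R]$, and we let $k\to\infty$.
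\end{proof}

\section{Hausdorff dimension of the set of two-sided points of finite order}\label{sec:dim}

In this section $g$ and $\Gamma$ are only smooth. Fix a chart in which $\Gamma$ is flat, and a compact set $\Gamma'\subset\Gamma$ in it. \emph{Normalized coordinates} at $Z\in\Gamma'$ are obtained by an affine change which makes $Z=0$, $\Gamma=\{t=0,y=0\}$ and $g(0)$ Euclidean.

\subsection{Distance to minimal graphs containing the boundary}
Let $D_r$ be the ball of radius $r$ in $\mathbb C^n$, and let $g^{(k)}$ be the Taylor polynomial of $g$ of degree $k$ at $Z$. Let $\mathcal F_k(Z,r)$ consist of the $g^{(k)}$-minimal submanifolds which, in some normalized coordinates, have the form $r\cdot{\rm graph}(\varphi|_{B_8})$. Here $\varphi$ is required to be holomorphic on $D_8$, with $|\varphi|\le1$ and $\varphi=0$ for $t=0$. By the Cauchy--Kovalevskaya theorem this family is non-empty for small $r$. Define
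\[
\eps_k(Z,r)=r^k+\inf_{M\in\mathcal F_k(Z,r)}\Big(r^{-n-2}\int_{\bB_{2r}}\dist^2(X,M)\,d\|T\|\Big)^{1/2},
\]
using the $g$-mass. By the Schwarz lemma, members of $\mathcal F_k(Z,r)$ restrict to members of $\mathcal F_k(Z,\sigma r)$ for $\sigma\le1$. Thus
\begin{equation}\label{trivial}
\eps_k(Z,\sigma r)\le\sigma^{-n}\eps_k(Z,r).
\end{equation}

\begin{lemma}\label{campanato}
If $Z$ is two-sided and of finite order, there is an integer $\mu$ such that $\eps_k(Z,r)\ne O(r^\mu)$ for all $k>\mu$.
\end{lemma}

\begin{proof}
Suppose that for every $\mu\ge3$ there is $k>\mu$ with $\eps_k(Z,r)=O(r^\mu)$, and choose nearly optimal $M_r$. Every tangent cone at $Z$ lies in a smooth limit of $M_r/r$, so it is flat. Hence, for small $r$, the submanifolds $M_r$ and $M_{r/2}$ are graphs of small slope over a common plane, and $\spt T$ projects onto the ball $B_{r/2}$ in that plane.

The two graphing functions differ by $O(r^{\mu+1})$ in mean square, and they solve the same elliptic system. So their $l$-th derivatives differ by $O(r^{\mu+1-l})$ on $B_{r/4}$. Summing over dyadic radii shows that the tangent planes at $Z$ converge.

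Write each $M_r$ as the graph of $\varphi_r$ over the limit plane, and sum again. We obtain a polynomial $p$ of degree less than $\mu$, vanishing for $t=0$, with $|D^l(\varphi_r-p)|\le Cr^{\mu-l}$ on $B_{r/4}$ for $l\le2$. Hence $H(p)=O(|x|^{\mu-2})$. By Lemma~\ref{estimates}, $|y-p|=O(|x|^\mu)$ on $\spt T$. The polynomials for different $\mu$ are therefore compatible. Borel's lemma now shows that $Z$ has infinite order.
\end{proof}

We use the Cauchy--Kovalevskaya theorem once more, in the following form. There is $\theta=\theta(n,m)\in(0,\frac1{100})$ with this property. Let $g_j\to g_{\rm eucl}$ be polynomial metrics of bounded degree. Let $\varphi_j\to0$ be holomorphic on $D_2$, vanishing for $t=0$, with $g_j$-minimal graphs. Let $\eps_j\to0$, and let $\zeta$ be a harmonic polynomial which is odd in $t$. Then there are $\tilde\varphi_j$, vanishing for $t=0$ and with $g_j$-minimal graphs, such that
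\begin{equation}\label{CK}
(\tilde\varphi_j-\varphi_j)/\eps_j\to\zeta\quad\text{uniformly on }D_{8\theta}.
\end{equation}
Indeed, consider the Cauchy data $(0,\partial_t\varphi_j+\lambda\partial_t\zeta)$ for complex $|\lambda|\le\lambda_0(\zeta)$. The solutions are bounded on a fixed ball and holomorphic in $\lambda$. They converge to the Euclidean solutions, whose $\lambda$-derivative at $0$ is $\zeta$. Take $\lambda=\eps_j$.

\subsection{A covering lemma and the proof of Theorem~\ref{C}}
Fix $k$. We call a scale $r$ \emph{good} for $Z$ if $\eps_k(Z,\theta r)\ge\theta^{k-1}\eps_k(Z,r)$.

\begin{lemma}\label{cover}
Fix $k\ge2$, $s>n-2$ and $\Theta=(q_++q_-)/2$. There is $L$ with the following property. Let $r\le L^{-2}$, and let $A\subset\Gamma'$ have $g$-diameter at most $r/10$. Suppose that at each point of $A$ the mass ratios of $T$ are within $1/L$ of $\Theta$ for all radii up to $Lr$. Suppose also that $r$ is good for some $Z\in A$. Then $A$ can be partitioned into finitely many sets of diameters at most $\theta^{j_l}r/10$, with integers $1\le j_l\le L$ and $\sum_l\theta^{sj_l}\le1$.
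\end{lemma}

\begin{proof}
Take counterexamples $(A_j,Z_j,r_j)$ with $L\to\infty$, and rescale by $r_j$ in normalized coordinates at $Z_j$. The closures of the rescaled sets subconverge to a compact set $A_\infty$. It suffices to show that $\mathcal H^s(A_\infty)=0$, because a finite open cover of $A_\infty$ then gives the partition for large $j$.

The rescaled currents $T_j$ subconverge to a cone of density $\Theta$, which is a cone about every point of $A_\infty$. It is thus invariant along the span of $A_\infty$. We are done unless this span has dimension $n-1$, in which case the cone is flat.

In that case $\eps_j:=\eps_k(Z_j,r_j)\to0$. Choose $M_j\in\mathcal F_k(Z_j,r_j)$ for which the distance term is at most $\eps_j$. The submanifolds $M_j/r_j$ converge to the plane of the cone. Over that plane they are graphs of holomorphic functions $\varphi_j\to0$ on $D_2$. For the rescaled metric $g$ we have $H(\varphi_j)=O(r_j^{k+1})=o(\eps_j)$. Let $f$ be the blow-up given by Lemma~\ref{blowup}.

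Suppose $f$ is trivial. Approximate its free value by odd harmonic polynomials and use \eqref{CK}. This gives $\limsup\eps_k(Z_j,\theta r_j)/\eps_j\le\theta^k$, which is impossible because $r_j$ is good. So $f$ is non-trivial. By Corollary~\ref{persist} and Lemma~\ref{linear}, $\dim_{\mathcal H}A_\infty\le n-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By stratification and Lemma~\ref{campanato}, it suffices to fix $q_\pm$ and $\mu$ and to bound the dimension of the following set $S$. It consists of the points $Z\in\Gamma'$ of density $(q_++q_-)/2$ with $\eps_k(Z,r)\ne O(r^\mu)$ for all $k>\mu$.

Fix a large $k$ and $s>n-2$, and let $L$ be as in Lemma~\ref{cover}. For $Z\in S$, let $b_Z(J)$ count the indices $i<J$ for which $\theta^i$ is not good. By \eqref{trivial},
\[
\eps_k(Z,\theta^J)\le C_Z\,\theta^{(k-1)b_Z(J)-nJ},
\]
while $\eps_k(Z,\theta^J)\ge\theta^{\mu J}$ for infinitely many $J$. For those $J$,
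\begin{equation}\label{count}
(k-1)\,b_Z(J)\le(\mu+n)J+C_Z .
\end{equation}

The set $S$ is a countable union of sets $A$, each satisfying the diameter and mass ratio hypotheses of Lemma~\ref{cover} at some scale $\theta^{i_0}$. We subdivide such a set repeatedly. A piece of level $i$ has diameter at most $\theta^i/10$. If $\theta^i$ is good for one of its points, we subdivide the piece by Lemma~\ref{cover}. Otherwise we call it bad and split it into $C_0$ pieces of level $i+1$, where $C_0$ is independent of $k$.

Give a piece of level $i$ with $b$ bad ancestors the weight $\theta^{si}C_0^{-b}$. Subdivision does not increase the total weight. Given $i_1$, stop at the first piece with $i\ge i_1$ and $(k-1)b\le(\mu+n+1)i$. Levels increase by at most $L$ at each step, so by \eqref{count} every point lies in a stopped piece. The stopped pieces satisfy
\[
\sum\theta^{(s+\gamma)i}\le1,\qquad\gamma=\frac{(\mu+n+1)\log C_0}{(k-1)|\log\theta|}.
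\]
Since $i_1$ is arbitrary, $\dim_{\mathcal H}S\le s+\gamma$. Let $k\to\infty$ and $s\downarrow n-2$.
\end{proof}

\section{Exponential decay at points of infinite order}\label{sec:gevrey}

We use the standard inequalities $|Dp|_1\le Cj|p|_1$ and $\sup_{B_1}|p|\le Cj^{n/2}|p|_1$ for homogeneous polynomials $p$ of degree $j\ge1$. Both follow by expanding in spherical harmonics.

\subsection{A sharp estimate for the polynomial Dirichlet problem}

\begin{lemma}\label{poly}
Let $F$ be a homogeneous polynomial of degree $N-2$. There is a homogeneous polynomial $p$ of degree $N$ with $\Delta p=F$, $p=0$ on $\{t=0\}$, and $|p|_1\le CN^{-1}|F|_1$.
\end{lemma}

\begin{proof}
We may use $L^2$ norms on the unit sphere. Expand in an orthogonal basis of homogeneous harmonic polynomials of $x'$. It suffices to treat the component of $F$ along one of them, say $h$, of degree $\ell$.

Put $k=N-\ell$ and $\gamma=\ell+(n-3)/2\ge-1/2$. Let $G_i$ be the orthonormal polynomials for the weight $(1-t^2)^\gamma$. The polynomials $\Upsilon_i=h(x')|x|^iG_i(t/|x|)$ are harmonic. After normalizing $h$, they are orthonormal on the sphere. Write $F=\sum F_i|x|^{k-i-2}\Upsilon_i$, summing over $i\le k-2$ with $i\equiv k\bmod2$. Put
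\[
p=c_k\Upsilon_k+\sum c_i|x|^{k-i}\Upsilon_i,\qquad c_i=\frac{F_i}{(k-i)(k+i+2\ell+n-2)} .
\]
Then $\Delta p=F$ and $|c_i|\le|F_i|/((k-i)N)$. If $k$ is odd, take $c_k=0$. If $k$ is even, take $c_k=-\sum c_iG_i(0)/G_k(0)$. In both cases $p$ vanishes for $t=0$.

It remains to bound $c_k$. We have $tG_i=b_{i+1}G_{i+1}+b_iG_{i-1}$, where
\[
b_1^2=\frac1{2\gamma+3},\qquad b_i^2=\frac{i(i+2\gamma)}{(2i+2\gamma)^2-1}\quad(i\ge2).
\]
The sequence $b_i^2/i$ is non-increasing. Hence $G_i(0)^2\le\frac{i+2}{i+1}G_{i+2}(0)^2$, and so $G_i(0)^2\le\frac{k+1}{i+1}G_k(0)^2$. Since $\sum_{i<k}\frac{k+1}{(i+1)(k-i)^2}\le C$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Induction on the degree}

\begin{theorem}\label{decay}
Let $g$ and $\Gamma$ be of class $G^2$, and let $Z$ be a two-sided point of infinite order. After a suitable dilation of normalized $G^2$ coordinates at $Z$, there is $c'>0$ with the following property. For each small $r$ there is $\varphi$ satisfying $(\star)$ on $B_{2r}$, with $\varphi(0)=0$, $D\varphi(0)=0$, $\|\varphi\|_{C^7}\le\delta_0^2$ and
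\[
\sup_{\spt T\cap\bC_{2r}}|y-\varphi|+\|H(\varphi)\|_{C^5(B_{2r})}\le e^{-c'/r}.
\]
\end{theorem}

\begin{proof}
Take $T_ZM$ horizontal, and let $\sum_{j\ge2}p_j$ be the Taylor series of the function whose graph is $M$. Each $p_j$ vanishes for $t=0$. Put $\varphi_N=\sum_{j\le N}p_j$. Then $H(\varphi_N)=O(|x|^{N-1})$, and $|y-\varphi_N|=O(|x|^{N+1})$ on $\spt T$. In this proof $\|\cdot\|_r$ refers to the $g$-mass.

We choose first a small constant $c$, and then a much smaller constant $\sigma$. Constants $C$ are independent of $c$, $\sigma$ and $N$, while $C_c$ may depend on $c$. Put
\[
R_j=\frac cj,\qquad\rho_j=1.1\,R_j,\qquad A_j=\sigma\Big(\frac{2.2}c\Big)^jj!\,.
\]
Then $A_{j+1}=2.2\,A_j/R_{j+1}$. Since $2.2\cdot1.1<0.9\,e$, Stirling's formula gives
\begin{equation}\label{small}
A_j\rho_j^j\le C\sigma(0.9)^j .
\end{equation}
After a dilation, $(\star)$ holds on $B_1$ with $\varphi=0$, and $\|y\|_r\le A_2r^2$. We may also assume $|D^jg|\le\sigma(j!)^2$ for $j\ge1$, as a multilinear form on complex vectors. We prove by induction on $N\ge2$ that
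\begin{equation}\label{IN}
\|y-\varphi_{N-1}\|_r\le A_Nr^N\qquad\text{for }0<r\le R_N .
\end{equation}
Assume this up to $N$. Letting $r\to0$ gives $|p_j|_1\le A_j$ for $j\le N$.

\emph{Step 1: The mean curvature of $\varphi_N$.} By \eqref{small},
\[
|D^l\varphi_j(\lambda x)|\le C_c\sigma\qquad(l\le9,\ j\le N,\ x\in B_1,\ \lambda\in\mathbb C,\ |\lambda|\le\rho_j).
\]
Likewise $g^{(j)}$ is $C\sigma$-close to $g_{\rm eucl}$ in $C^2$ on the complex ball of radius $2\rho_j$. Write
\[
H(\varphi)-\Delta\varphi=\mathsf A(g,D\varphi)D^2\varphi+\mathsf B(g,D\varphi)Dg,
\]
where $\mathsf A,\mathsf B$ are analytic, $\mathsf A(g_{\rm eucl},0)=0$, and $g$ is evaluated on the graph. Let $\mathcal N_j$ be the right side for the pair $(g^{(j)},\varphi_j)$, so that $\mathcal N_0=0$.

The map $\lambda\mapsto(\mathcal N_j-\mathcal N_{j-1})(\lambda\,\cdot)$ is holomorphic on $\{|\lambda|\le\rho_j\}$. There $|\mathsf A|\le C\rho_j$, so its $|\cdot|_1$ norm is at most
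\[
C\rho_j^{j-1}\big(|D^2p_j|_1+|Dp_j|_1+|p_j|_1+\sigma j\,2^jj!\big)\le Cj^2A_j\rho_j^{j-1}.
\]
By Cauchy's estimate, the homogeneous part of degree $l$ of $\mathcal N_j-\mathcal N_{j-1}$ has norm at most $Cj^2A_j\rho_j^{j-1-l}$. Note that $A_j\rho_j^{j-N}\le2^{j-N}A_N$ and $\rho_j\ge\rho_N$. Summing over $j\le N$, we see that for $l\ge N-1$ the part of degree $l$ of $\mathcal N_N$ has norm at most $CN^2A_N\rho_N^{N-1-l}$.

Replacing $g^{(N)}$ by $g$ changes $H(\varphi_N)$ by at most $CN^2A_N|x|^N$. The terms of degree below $N-1$ cancel. Therefore $H(\varphi_N)=F_0+F_1$, where $F_0$ is a homogeneous polynomial of degree $N-1$ and
\begin{equation}\label{residual}
|F_0|_1\le CN^2A_N,\qquad|F_1|_r\le CN^2A_Nr^N/R_N\quad(r\le R_N).
\end{equation}
The same bounds, with an extra factor $CN^{n/2}$, hold for the suprema. The same argument applies with $N-1$ in place of $N$.

\emph{Step 2: Removal of the resonant term.} By Lemma~\ref{poly}, there is a homogeneous $p$ of degree $N+1$, vanishing for $t=0$, with $\Delta p=-F_0$ and
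\[
|p|_1\le CNA_N\le Cc\,A_{N+1}.
\]
Put $\tilde\varphi=\varphi_N+p$. It satisfies $(\star)$ on $B_{R_N}$ with $\delta\le C_c\sigma$. We have $H(\tilde\varphi)=F_1+O(|x||D^2p|+|Dp|+|p|)$, and hence
\begin{equation}\label{Htilde}
|H(\tilde\varphi)|_r\le Cc\,NA_{N+1}r^N/R_N\qquad(r\le R_N),
\end{equation}
again with an extra factor $CN^{n/2}$ for the supremum.

\emph{Step 3: Use of convexity.} Let $\mu=N+1$, $R=R_{N+1}$ and $R'=(1+\frac1{2\mu})R$, so that $R_N-R'\ge R/(2N)$. Apply Lemma~\ref{estimates} to $\varphi_{N-1}$ on balls of radius $r/(4N)$, using \eqref{IN}, Step 1 and \eqref{small}. For $r\le R'$ this gives $\be(B_r)\le C_c\sigma N^C(0.9)^Nr^n$. Consequently $\|p_N\|_r\le1.01|p_N|_r$ and $\|p\|_r\le1.01|p|_r$, if $\sigma$ is small. Thus
\begin{equation}\label{outerbound}
\|y-\tilde\varphi\|_r\le2.05\,A_Nr^N\qquad(r\le R').
\end{equation}
Let $v$ be the height relative to $\tilde\varphi$. For $R\le r\le R'$, \eqref{outerbound} gives $r^{-\mu}\|v\|_r\le0.94\,A_{N+1}$.

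Put $A=\max\{A_{N+1},\,2\sup_{r\le R'}r^{-\mu}\|v\|_r\}$. This is finite because $Z$ has infinite order. We apply Lemma~\ref{convex} with $\eta=Cc$. Condition (b) follows from \eqref{Htilde}. Condition (c) follows from \eqref{outerbound}, \eqref{Htilde} and \eqref{small}, with one choice of $\sigma$ for all $N$.

A bounded convex function on $(-\infty,\log R]$ is non-decreasing. Therefore
\[
\sup_{r\le R'}r^{-2\mu}\|v\|_r^2\le(0.95\,A_{N+1})^2+Cc\,A^2 .
\]
For small $c$ this gives $\|y-\tilde\varphi\|_r\le0.97\,A_{N+1}r^{N+1}$ for $r\le R$. Adding back $p$ proves \eqref{IN} for $N+1$.

\emph{Step 4: Conclusion.} Given $r$, choose $N$ with $R_{N+1}<4r\le R_N$, and take $\varphi=\varphi_{N-1}$. By \eqref{IN}, Step 1, \eqref{small} and Lemma~\ref{estimates}, both $|y-\varphi|$ and $|H(\varphi)|$ are at most $C_cN^C(0.9)^N$ over $B_{2r}$. The $C^5$ estimate follows by interpolation, since $H(\varphi)$ is bounded in $C^7$.
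\end{proof}

\section{A uniqueness theorem of Watson type on one side of the boundary}\label{sec:watson}

We now work over $\{t>0\}$, where $T$ has no boundary. The same arguments apply over $\{t<0\}$. Let $W(x)$ be the diameter of $\spt T\cap\pi^{-1}(x)$. Let $\bar y(x)=q_+^{-1}\langle T,\pi,x\rangle(y)$ be the barycenter of the slice.

\begin{theorem}\label{watson}
Under the conclusion of Theorem~\ref{decay}, $W$ vanishes on an open ball in $\{t>0\}$ which is tangent to $\{t=0\}$ at the origin.
\end{theorem}

\subsection{Local improvement of a comparison graph}

\begin{lemma}\label{center}
Assume $(\star)$ on a ball $B_1(x_0)\subset\{t>0\}$, with $\|\varphi\|_{C^{6,1/2}}$ and
\[
\eps=\sup_{\spt T}|y-\varphi|+\|H(\varphi)\|_{C^{4,1/2}}
\]
sufficiently small. Then there is $\tilde\varphi$ on $B_{1/4}(x_0)$ with
\[
\|\tilde\varphi-\varphi\|_{C^{6,1/2}}\le C\eps,\qquad\|H(\tilde\varphi)\|_{C^{4,1/2}}+\|\bar y-\tilde\varphi\|_{L^1}\le C\eps^2,
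\]
and $|y-\tilde\varphi|\le C\sup W+C\eps^{3/2}$ on $\spt T\cap\bC_{1/8}(x_0)$.
\end{lemma}

\begin{proof}
Let $B=B_{1/2}(x_0)$, so that $\be(B)\le C\eps^2$. Let $J$ be the linearization of $H$ at $\varphi$. It is formally self-adjoint and close to $\Delta$. Expand the first variation of $T$ along $\zeta(x)\cdot\partial_y$ to first order about the graph of $\varphi$, and integrate by parts using $\partial T=0$. This gives
\[
\Big|\int H(\varphi)\cdot\zeta+(\bar y-\varphi)\cdot J\zeta\Big|\le C\eps^2\|\zeta\|_{C^1}\qquad(\zeta\in C_c^\infty(B)).
\]
For $p>n$ we have $\|\zeta\|_{C^1}\le C\|J\zeta\|_{L^p}$. By the Hahn--Banach theorem, the integral equals $\int w\cdot J\zeta$ for some $w$ with $\|w\|_{L^{p'}}\le C\eps^2$. Then $u=\bar y-\varphi-w$ solves $Ju=-H(\varphi)$, and $\|u\|_{L^1}\le C\eps$. By the Schauder estimates, $\tilde\varphi=\varphi+u$ satisfies the displayed bounds.

Apart from a portion of $T$ of mass $O(\eps^2)$, the measure $\|T\|$ is given by slices consisting of $q_+$ positive points. On such a slice $|y-\bar y|\le W$ and $|\bar y-\tilde\varphi|\le C\eps$. Hence $\int|y-\tilde\varphi|^2d\|T\|\le C\sup W^2+C\eps^3$, and Lemma~\ref{estimates} gives the last bound.
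\end{proof}

\subsection{Proof of Theorem~\ref{watson}}
We use the inverted variable $z=x/|x|^2$. After a further dilation, both $W(x)$ and the errors in Theorem~\ref{decay}, with $r=|x|$, are at most $e^{-1000|z|}$ for large $|z|$. Let $L$ be a large constant. On $\{z_n>L/2\}$, and for $\tau\ge1$, put
\[
\Psi=z_n-\sqrt{Lz_n},\qquad\psi_\tau=\tau(\Psi-1)+\sqrt\tau+7|z|-z_n\log|z|,\qquad\mathsf m(\tau)=\sup We^{\psi_\tau}.
\]
Since $\psi_\tau\le7|z|$ for $|z|\ge e^\tau$, the function $\mathsf m$ is continuous. Also $\mathsf m(1)<1$. If $\mathsf m(\tau)<1$ for all $\tau$, then $W=0$ on $\{\Psi>1\}$, which is a ball of the required kind. So let $\tau$ be the first value with $\mathsf m(\tau)=1$. We shall show that $\mathsf m(\tau)\le1/2$.

Below, constants are independent of $L$ and $\tau$, and $\Pi$ denotes any factor of the form $(\tau|z|)^C$. Put
\[
\Omega=\{\psi_\tau>100|z|\},\qquad\overline W=\min\{e^{-\psi_\tau},\,e^{-500|z|-\tau^{1/4}}\}.
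\]
For any fixed $\beta>0$, the product $\Pi\,\overline W^\beta$ tends to zero uniformly as $L\to\infty$. On the bounded set $\Omega$ we have
\begin{equation}\label{Omega}
\Psi>1-\tau^{-1/2},\qquad z_n>L,\qquad\tau\Psi/z_n-\log|z|\ge93 .
\end{equation}

\emph{Step 1: Bounds for $W$ near $\Omega$.} Let $z_0\in\Omega$ and $0<\ell\le1$. We claim that
\begin{equation}\label{multi}
W\le\exp\big(-500|z_0|-\min\{\ell^{-1/2},\tau^{1/4}\}\big)\qquad\text{for }|z-z_0|\le\ell .
\end{equation}
Put $\tau'=\min\{\ell^{-2},\tau\}/16$. If $\tau'\le|z_0|^4$, the claim follows from $W\le e^{-1000|z|}$. Otherwise, \eqref{Omega} gives $\Psi-1\ge-\frac12(\tau')^{-1/2}$ on the ball. Then $\psi_{\tau'}\ge\frac12\sqrt{\tau'}-|z|\log|z|$, and the claim follows from $\mathsf m(\tau')\le1$. Combined with $\mathsf m(\tau)=1$, it shows that $W\le C\overline W(z_0)$ for $|z-z_0|\le1/\tau$.

\emph{Step 2: A comparison graph over $\Omega$.} Let $x_0$ correspond to $z_0\in\Omega$. Put $\ell_i=8^{-i-1}|x_0|^2$, so that $|z-z_0|\le8^{-i}$ on $B_{\ell_i}(x_0)$. Start from the graph given by Theorem~\ref{decay}, and apply Lemma~\ref{center}, rescaled, successively on these balls. The scale-invariant errors satisfy $\eps_0\le e^{-900|z_0|}$ and
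\[
\eps_{i+1}\le C\ell_i^{-1}\sup_{B_{\ell_i}(x_0)}W+C\eps_i^{3/2}.
\]
Let $I=\lceil C_2\log(\tau|z_0|)\rceil$, with $C_2$ a large constant. By \eqref{multi} and induction, $\eps_i\le\ell_i^7$ for $i\le I+1$, provided $L$ is large. The corrections therefore have a small sum in the unscaled $C^{6,1/2}$ norm, so the iteration is legitimate.

Once $8^i\ge\tau$, we have $\eps_{i+1}\le\max\{C\ell_I^{-1}\overline W(z_0),\,\eps_i^{5/4}\}$. Since $|\log\overline W|\le C\tau|z|$, the choice of $C_2$ gives $\eps_I\le\Pi\overline W(z_0)$. The next graph $\varphi_{x_0}$ thus satisfies, on a ball of radius $\ell_{I+1}\ge\Pi^{-1}$,
\[
|y-\varphi_{x_0}|\le\Pi\overline W,\qquad\|H(\varphi_{x_0})\|_{C^{4,1/2}}+\|\bar y-\varphi_{x_0}\|_{L^1}\le\Pi\overline W^2 .
\]
Overlapping balls have comparable radii and comparable values of $\overline W$. The difference of two such functions solves a linear elliptic system, so it is at most $\Pi\overline W^2$ in $C^6$ on the overlap of slightly smaller balls. A Whitney partition of unity now gives $\varphi$ satisfying $(\star)$ on $\Omega$, with
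\[
|\varphi|+|D\varphi|\le C|x|,\qquad|v|\le\Pi\overline W,\qquad|H|\le\Pi\overline W^2 .
\]
By Lemma~\ref{estimates}, over each of the small balls $B$ we have
\begin{equation}\label{local}
\int\vartheta^2d\|T\|\le\Pi\overline W^2|B|,\qquad\int\vartheta^3d\|T\|\le\Pi\overline W^{2+\alpha}|B| .
\end{equation}

\emph{Step 3: Convexity of the weight.} In Steps 3 and 4, derivatives are taken in $z$ unless marked otherwise. Put
\[
\psi=\psi_\tau+\alpha|z|,\qquad\kappa=|z|^{-1}+\tau L^{1/2}z_n^{-3/2}.
\]
The vector $D\psi$ differs from $(\tau\Psi'-\log|z|)e_n$ by at most $8$. By \eqref{Omega}, this coefficient is at least $93+\frac\tau2\sqrt{L/z_n}$ on $\Omega$. In particular $D_n\psi\ge0.9|D\psi|$ and $1\le|D\psi|\le2\tau$.

On any $2$-plane, the trace of $D^2|z|$ is at least $1/|z|$, and that of $D^2(z_n\log|z|)$ is at most $6/|z|$. Also $\Psi''=\frac14L^{1/2}z_n^{-3/2}$. Hence the trace of $D^2\psi$ is at least $\kappa/5$ on every $2$-plane containing $D\psi$. Moreover, on $\Omega$,
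\begin{equation}\label{weight}
|D^2\psi|\le C\kappa,\qquad|D^3\psi|+|D\kappa|+|z|^{-2}|D\psi|\le\frac{C\kappa}L,\qquad\kappa\le\frac CL|D\psi| .
\end{equation}

In the variable $z$ we can write $a(P,P)\,dx=|\nabla v|^2\,|z|^{4-2n}dz$. Here $\nabla v$ is the slope $P$ expressed in $z$, and its norm is taken in a Riemannian metric $\hat h$. Since $a=I+O(|x|)$, we have $|D^l(\hat h-I)|\le C|z|^{-1-l}$ for $l\le2$. From now on $\nabla$ and $\nabla^2$ refer to $\hat h$. We write $\Delta$ for the Laplacian associated with $\hat h$ and the measure $|z|^{4-2n}dz=|z|^4dx$.

Put $e=\nabla\psi/|\nabla\psi|$. By \eqref{weight}, the trace of $\nabla^2\psi$ is at least $\kappa/6$ on $2$-planes containing $e$. Set
\[
\lambda=\frac\kappa{20}-\nabla^2\psi(e,e),\qquad b=\Delta\psi-2\lambda .
\]
Then $\nabla^2\psi-\lambda\hat h\ge\kappa/10$ on $e^\perp$. Again by \eqref{weight},
\begin{equation}\label{lower}
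|\nabla b|\le\frac{C\kappa}L,\qquad\lambda^2+(\Delta\psi)^2\le\frac CL\kappa|\nabla\psi|^2 .
\end{equation}

\emph{Step 4: The Carleman estimate.} Put $w=e^\psi v$ and $\mathsf Kw=2\nabla\psi\cdot\nabla w+(\Delta\psi)w$. For a smooth single-valued $v$ we have $e^\psi\Delta v=\Delta w+|\nabla\psi|^2w-\mathsf Kw$. Integration by parts shows that $-e^\psi\Delta v\cdot(\mathsf Kw-2\lambda w)$ equals, up to a divergence,
\begin{align*}
\mathcal Q={}&\mathsf Kw\cdot(\mathsf Kw-2\lambda w)+2(\nabla^2\psi-\lambda\hat h)(\nabla w,\nabla w)\\
&+2(\nabla^2\psi+\lambda\hat h)(\nabla\psi,\nabla\psi)|w|^2+w\cdot(\nabla b\cdot\nabla w).
\end{align*}
The first term is at least $2|\nabla\psi|^2|\nabla_ew|^2-C(\lambda^2+(\Delta\psi)^2)|w|^2$. The second is at least $\frac\kappa{10}|\nabla w|^2-C\kappa|\nabla_ew|^2$. The third equals $\frac\kappa{10}|\nabla\psi|^2|w|^2$. By \eqref{weight} and \eqref{lower}, for large $L$,
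\begin{equation}\label{positive}
\mathcal Q\ge\frac\kappa{20}\big(|\nabla w|^2+|\nabla\psi|^2|w|^2\big).
\end{equation}

We transfer this computation to $T$. Let $\chi$ be a smooth function of $\psi_\tau/|z|$, with values in $[0,1]$, equal to $0$ below $200$ and to $1$ above $300$. The multiplier $\chi e^\psi(\mathsf Kw-2\lambda w)$ equals $\nabla_Vv+\phi v$, where
\[
V=2\chi e^{2\psi}\nabla\psi,\qquad\phi=\chi e^{2\psi}(2|\nabla\psi|^2+b).
\]
Subtract \eqref{inner} from \eqref{outer} for these choices. For single-valued $v$, the quadratic part of the integrand has the same integral as $\chi|z|^4\mathcal Q$ plus terms containing derivatives of $\chi$. Both expressions are quadratic forms in $(v,P)$ with scalar coefficients. So their difference has the form $|v|^2\dv Y+2v\cdot PY$, where $|Y|+|DY|\le\Pi e^{2\psi}$. By \eqref{stokes}, this difference contributes only cubic errors.

Three kinds of error remain: the terms containing derivatives of $\chi$, the terms containing $H$, and the cubic terms. Where $\chi$ is not constant, $e^{\psi_\tau}\overline W\le e^{-200|z|-\tau^{1/4}}$. Everywhere, $e^{2\psi_\tau}\overline W^{2+\alpha}\le\overline W^\alpha$. By Step 2, the total of these errors is at most
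\[
\int_\Omega\Pi\,e^{-\alpha(100|z|+\tau^{1/4})}\,dz\le e^{-\alpha\tau^{1/4}/2}.
\]

We must also absorb the first error terms in \eqref{outer} and \eqref{inner}. Apart from derivatives of $\chi$, the components in the $x$ coordinates satisfy
\[
|V|+|D_xV|+|\phi|\le C\chi e^{2\psi}|\nabla\psi|^2,\qquad|D_x\phi|\le C\chi|z|^2e^{2\psi}|\nabla\psi|^3 .
\]
Also $|P|\le C|z|^2|\nabla v|$. These terms are therefore bounded by
\[
C\int^*\chi|z|^4\cdot|z|^{-2}|\nabla\psi|\big(|\nabla w|^2+|\nabla\psi|^2|w|^2\big),
\]
which is absorbed by \eqref{positive} in view of \eqref{weight}. We conclude that
\begin{equation}\label{carleman}
\int^*\chi e^{2\psi}|v|^2\le Ce^{-\alpha\tau^{1/4}/2}.
\end{equation}

\emph{Step 5: Conclusion.} Where $\psi_\tau\le400|z|$, we have $We^{\psi_\tau}\le e^{-600|z|}$. At any other point, apply Lemma~\ref{estimates} on a ball of radius $\Pi^{-1}$ on which $\chi=1$. By \eqref{carleman} and \eqref{local},
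\[
We^{\psi_\tau}\le\Pi\,e^{-\alpha|z|-\alpha\tau^{1/4}/4}+\Pi\overline W\le\tfrac12
\]
for large $L$. Thus $\mathsf m(\tau)\le1/2$, a contradiction. \qed

\section{Regularity at points of infinite order and sharpness of the Gevrey exponent}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{D}]
Use the coordinates of Theorem~\ref{decay}. Let $T_k$ be the multiplicity one current carried by the part of the interior regular set where $T$ has multiplicity $k$. Then $T=\sum kT_k$ and $\|T\|=\sum k\|T_k\|$. By Almgren's theorem \cite{Alm,DS16}, the interior singular set is $\mathcal H^{n-1}$-null. So $\partial T_k$ is supported in $\Gamma$ and is a constant multiple of $\cur\Gamma$ (\cite[4.1.7, 4.1.15, 4.1.20]{Fed}; cf.\ \cite[Theorem~2.1]{DDHM}).

It follows that $\pi_\#T_k$ has constant multiplicities $d_k^\pm$ on $\{\pm t>0\}$, and that $\partial T_k=(d_k^+-d_k^-)\cur\Gamma$. By Theorem~\ref{watson}, over an open subset of $\{\pm t>0\}$ almost every slice of $T$ is a single point of multiplicity $q_\pm$. Hence $(d_k^+,d_k^-)$ equals $(1,0)$ for $k=q_+$, equals $(0,1)$ for $k=q_-$, and vanishes for all other $k$.

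Each of $T_{q_+}$ and $T_{q_-}$ thus has density at least $1/2$ at $Z$. Since $\Theta(T,Z)=(q_++q_-)/2$, both densities equal $1/2$. Every other $T_k$ is a minimizing cycle of density zero at $Z$, so it vanishes near $Z$. Finally, $T_{q_+}+T_{q_-}$ is a minimizing cycle of density one at $Z$. By Allard's interior regularity theorem \cite{All72}, its support is a smooth submanifold near $Z$, and this support is $\spt T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorems~\ref{C} and~\ref{D}, the two-sided singular points have dimension at most $n-2$. By stratification, outside another set of dimension at most $n-2$, the remaining points of $\Gamma$ have density $q_0/2$. The singular points of that density form an $(n-3)$-rectifiable set by \cite[Theorem~B]{FR}, and there are none when $q_0=1$ by \cite{All}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $\beta=1/(s-1)$, so that $d<1-\beta$. Let $E\subset[0,1]$ be the self-similar Cantor set with ratio $\lambda=2^{-1/d}$, which has dimension $d$. Let $E_k$ be the set of left endpoints of its $2^k$ intervals of generation $k$. Define
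\[
h(\zeta)=\sum_{k\ge0}\ \sum_{a\in E_k}\frac{\lambda^{k(1-\beta)}}{\lambda^k-i(\zeta-a)},\qquad f=e^{-h}.
\]
Since $2\lambda^{1-\beta}<1$, the function $h$ is holomorphic near $\{{\rm Im}\,\zeta\ge0\}\setminus E$.

Let $\zeta$ be a point of that set, in a fixed bounded region, and put $\rho=\dist(\zeta,E)$. Every term has positive real part. A single term with $\lambda^k$ comparable to $\rho$ gives ${\rm Re}\,h(\zeta)\ge c\rho^{-\beta}$. An interval of length $r\ge\lambda^k$ contains at most $C(r/\lambda^k)^d$ points of $E_k$. Hence, on the disk of radius $c\rho$ about $\zeta$,
\[
|h'|\le C\sum_{\lambda^k\ge\rho}\lambda^{-k(1+\beta)}+C\sum_{\lambda^k<\rho}\lambda^{k(1-\beta-d)}\rho^{d-2}\le C\rho^{-1-\beta}.
\]
So $|f|\le\exp(-c\rho^{-\beta})$ on a smaller disk, of radius still comparable to $\rho$. By Cauchy's estimates,
\[
|f^{(j)}(\zeta)|\le j!\,(C/\rho)^j\exp(-c\rho^{-\beta})\le C^{j+1}(j!)^s .
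\]
Thus $f$, extended by zero on $E$, is of class $G^s$ on the closed upper half-plane.

In $\mathbb C^2$, let
\[
T_0=q_0\cur{{\rm graph}(f|_{\{{\rm Im}\,\zeta>0\}})}+\cur{\mathbb C\times\{0\}}.
\]
This current is calibrated by the K\"ahler form, and its boundary is $q_0$ times a curve of class $G^s$. Each point of $E\times\{0\}$ is two-sided. It is also singular, because $f$ has no zeros in the open half-plane. The product $T_0\times\cur{\R^{n-2}}$, included in $\R^{n+m}$, has the required properties.
\end{proof}

\end{document}
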